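\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amssymb,mathrsfs,enumitem}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.6em}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[2]{\par\smallskip\noindent\emph{Step (#1): #2.}}

\title[Acceleration Strata at Every Irrational Frequency]{Positive-Measure Acceleration Strata at Every Irrational Frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
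Let $\alpha$ be any irrational number, $N\ge2$ and $\lambda>1$. We prove that for a prevalent analytic $\delta$ and all small $\eps\ne0$, the Schr\"odinger operator with potential $2\lambda\cos(2\pi Nx)+\eps\delta(x)$ has a positive-measure set of spectral energies of each acceleration $1,\dots,N$. This answers a question of Avila, previously settled for Diophantine $\alpha$. The argument is not perturbative. For a prevalent analytic potential, on any interval where the Lyapunov exponent is positive, every integer between the least and the greatest acceleration occurs with positive measure. A current identity controls small imaginary phase shifts at all frequencies. The acceleration then counts the real zeros of finitely many eigenvalue branches, whose critical values can be moved independently.
\end{abstract}

\maketitle

\section{Introduction}

The acceleration is the integer that stratifies the spectrum in Avila's global theory. We determine which of its values typically occur with positive measure, under no arithmetic hypothesis.

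Let $\T=\R/\Z$ and fix $\rho>0$. Let $X$ be the real Banach space of $1$-periodic functions that are holomorphic for $|\im z|<\rho$, continuous up to the boundary and real on $\R$, with the supremum norm $\|\cdot\|_\rho$. For $V\in X$ and irrational $\alpha$, consider
\[
 (H_z\psi)(n)=\psi(n+1)+\psi(n-1)+V(z+n\alpha)\psi(n),\qquad n\in\Z.
\]
For real $z$ the spectrum $\Sigma=\Sigma(V,\alpha)$ does not depend on $z$. Put
\begin{gather*}
 A(z,E)=\begin{pmatrix}E-V(z)&-1\\1&0\end{pmatrix},\qquad
 A_m(z,E)=A(z+(m-1)\alpha,E)\cdots A(z,E),\\
 L(E,y)=\lim_{m\to\infty}\frac1m\int_\T\log\|A_m(x+iy,E)\|\,dx,\qquad
 \omega(E,y)=\frac1{2\pi}\partial_y^+L(E,y).
\end{gather*}
The Lyapunov exponent is $L(E)=L(E,0)$ and the acceleration is $\omega(E)=\omega(E,0)$. Lebesgue measure is written $|\cdot|$.

\begin{definition}[\cite{HuSY}]
A Borel set in $X$ is \emph{shy} if all its translates are null for some compactly supported probability measure. Its complement is then \emph{prevalent}.
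\end{definition}

For $V_0(x)=2\lambda\cos(2\pi Nx)$ with $\lambda>1$, every spectral energy has acceleration $N$. Avila asked whether typical perturbations of $V_0$ satisfy
\begin{equation}\label{eq:main}
 |\{E\in\Sigma(V,\alpha):\omega(E)=s\}|>0,\qquad s=1,\dots,N
\end{equation}
\cite[Section~2.1.4, item~(5)]{Avila}. We show that they do at every irrational frequency.

\begin{theorem}\label{thm:main}
Fix $\rho>0$, $N\ge2$, $\lambda>1$ and an irrational $\alpha$. There is $\eps_0>0$ with the following properties.
\begin{enumerate}
\item In the ball $\|V-V_0\|_\rho<\eps_0$, the potentials satisfying \eqref{eq:main} form an open dense set, and the remaining ones form a shy set.
\item There is a prevalent dense $G_\delta$ set $\mathcal P\subset X$ such that $V=V_0+\eps\delta$ satisfies \eqref{eq:main} for every $\delta\in\mathcal P$ and every real $\eps$ with $0<\|\eps\delta\|_\rho<\eps_0$.
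\end{enumerate}
\end{theorem}

Some exceptions are unavoidable, since $\omega\in N\Z$ when $V$ has period $1/N$. The phenomenon is not special to $V_0$.

\begin{theorem}\label{thm:global}
For every irrational $\alpha$ there is a prevalent dense $G_\delta$ set $\mathcal R\subset X$ with the following property. If $V\in\mathcal R$ and $L>0$ on an open interval $I$, then
\[
 |\{E\in I:\omega(E)=s\}|>0\qquad\text{for every integer $s$ with }\inf_I\omega\le s\le\sup_I\omega.
\]
\end{theorem}

Ge--Jitomirskaya--You proved that $\Sigma\cap\{L>0\}$ contains no interval, for every analytic $V$ and irrational $\alpha$ \cite[Theorem~1.1]{GJY2}. Thus $\inf_I\omega=0$. Since $\omega$ is upper semicontinuous and positive on $\Sigma\cap\{L>0\}$, we obtain the following.

\begin{corollary}\label{cor:typeI}
For $V\in\mathcal R$, the energies of acceleration one form a relatively open and dense subset of $\Sigma\cap\{L>0\}$.
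\end{corollary}

This is the supercritical part of \cite[Conjecture~1(1)]{GJY1} (see \cite[Section~1.2]{LWWZ}), with a prevalent residual set of potentials in place of an open dense one. The corollary is the only place where \cite{GJY2} is used. Two further results hold for all potentials.

\begin{theorem}\label{thm:all}
Let $\alpha$ be irrational, let $V\in X$, and let $L>0$ on a compact interval $I$.
\begin{enumerate}
\item If the interior of $I$ meets $\Sigma$, then $|\Sigma\cap I|>0$.
\item The function $\omega\in L^1(I)$ depends continuously on the potential and the irrational frequency at $(\alpha,V)$.
\end{enumerate}
\end{theorem}

For Diophantine $\alpha$, Avila's question was answered by Liang--Wang--Xu \cite{LWX}, using first-return cocycles, and by Li--Wang--Wang--Zhou \cite{LWWZ}, using the Aubry dual. Both split the $N$-fold upper spectral edge at first order in $\eps$. Theorem~\ref{thm:main} removes the Diophantine condition, and its threshold depends on $\delta$ only through $\|\delta\|_\rho$. On the other hand, these papers give an explicit open set of directions, and \cite{LWWZ} gives a lower bound of order $\eps$ for the measures. We obtain neither for general $\alpha$. Under a Diophantine condition, Theorem~\ref{thm:all}(i) follows from \cite{DGSV}.

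Several of our tools have earlier sources. The description of the acceleration by zeros appears in \cite{HS,LWX}. Cutting solutions where they are exponentially small follows Jitomirskaya--Krasovsky \cite{JK}. Counting flat parts of eigenvalue branches by B\'ezout's theorem, and bounding the number of resonant regions, come from Goldstein--Schlag \cite{GS1,GS2} and Han--Schlag--Yang \cite{HSY}. Separation of localized eigenvalues by the Wronskian goes back to \cite{FSW}. Lemma~\ref{lem:current} is a positive commutator argument in the spirit of \cite{Mourre}, and Lemma~\ref{lem:extra} belongs to Tur\'an's power sum method \cite{Turan}.

\subsection*{Proof strategy and organization}

Let $q$ be a large continued-fraction denominator of $\alpha$. Section~\ref{sec:shift} shows that $\omega(E)=\omega(E,e^{-\gamma q})$ outside an exponentially small set of energies. Liouville resonances do no harm here, because they only couple states whose eigenvalues move in the same direction with the phase. Section~\ref{sec:red} reduces the theorems to two propositions. Section~\ref{sec:branches} describes the operator near a fixed energy by finitely many eigenvalue branches, and Section~\ref{sec:count} shows that $2\omega$ counts their real zeros. A missing value of $\omega$ therefore forces two branches to share a critical value, up to an exponentially small error. Section~\ref{sec:trans} excludes such coincidences for typical potentials. Appendix~\ref{app} proves an extrapolation lemma used there.

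\subsection*{Notation and preliminary facts}

The letters $c,C$ denote positive constants that may change. We write $\|x\|_\T$ for the distance to $\Z$, $e_0$ for the unit vector at site $0$, and $\Psi(n)=(\psi(n),\psi(n-1))$. The operator $V'_x$ is multiplication by $V'(x+n\alpha)$, and $H^\Lambda_z$ is the Dirichlet restriction to an interval $\Lambda\subset\Z$. For real $z$ its eigenvalues are simple. We call $(E,y)$ \emph{hyperbolic} if the cocycle $A(\cdot+iy,E)$ is uniformly hyperbolic. We use the following facts.

\begin{enumerate}[label=\textup{(F\arabic*)}]
\item The function $L(E,\cdot)$ is even and convex, and $\omega(E,y)\in\Z$. If $L(E)>0$, then $E\in\Sigma$ if and only if $\omega(E)\ge1$ \cite{Avila}. The exponent is jointly continuous in $(\alpha,V,E,y)$ at irrational $\alpha$ \cite{BJ,AJS}. Hence $\omega$ is upper semicontinuous and locally bounded.
\item The pair $(E,y)$ fails to be hyperbolic if and only if $H_{x+iy}\psi=E\psi$ has a nonzero bounded solution for some $x$ \cite{DFLY}. For $y=0$ this means $E\in\Sigma$. Hyperbolicity is open in $(\alpha,V,E,y)$. Where it holds, $\omega(E,y)$ is locally constant, $H_{x+iy}-E$ is invertible, and the formula for the derivative of $L$ \cite{Avila} reads
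\begin{equation}\label{eq:deriv}
 2\pi\omega(E,y)=-\im\int_\T V'(x+iy)\,\langle e_0,(H_{x+iy}-E)^{-1}e_0\rangle\,dx.
\end{equation}
\item One has $\sup_x\log\|A_m(x,E)\|\le mL(E)+o(m)$ \cite{Furman}.
\item If $q<q'$ are consecutive denominators, then $\|q\alpha\|_\T<1/q'$, and any $q$ consecutive points of an orbit are $1/(2q)$-separated.
\item For $T\ge1$, $|y|\le\rho/2$ and bounded $E$, the set $\{x:\|A_\ell(x+iy,E)\|\le T\}$ is covered by $C\ell$ arcs on which $\|A_\ell\|\le2T$. Indeed, $\|A_\ell\|_{\rm HS}^2$ is within $1$ of a trigonometric polynomial of degree $C\ell$.
\end{enumerate}

\section{Small imaginary shifts and continuity of the acceleration}\label{sec:shift}

We first locate sites at which solutions are exponentially small. We then bound the set of energies carrying an approximate eigenvector of almost zero velocity. Outside these sets, a current identity gives hyperbolicity at all small heights.

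Fix $(\alpha,V)$ and a compact interval $I$ on which $L>0$. All statements of this section are uniform for potentials and irrational frequencies in a neighborhood of $(\alpha,V)$. The letter $q$ denotes a denominator of the frequency in question.

\subsection{Cuts}

\begin{lemma}\label{lem:cut}
There is $c_1>0$ such that, for each $\beta\in(0,1]$, the following holds in some neighborhood of $(\alpha,V)$ for $E\in I$, small $|\im z|$ and large $q$. If $H_z\psi=E\psi$ on an interval $\Lambda$ of at least $\lfloor\beta q\rfloor$ sites, then
\[
 \min_\Lambda|\Psi|\le e^{-c_1\beta q}\max_\Lambda|\Psi|.
\]
\end{lemma}

\begin{proof}
Put $L_*=\min_IL$ and $t=\beta L_*/200$. For $E_1\in I$, (F3) gives $m$ with $\sup_x\log\|A_m(x,E_1)\|<m(L(E_1)+t)$, which is an open condition. By submultiplicativity and (F1), for parameters near $(\alpha,V,E_1,0)$ and large $\ell$,
\[
 \log\|A_\ell(x+iy,E)\|\le\ell(L(E_1)+2t),\qquad
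 \int_\T\log\|A_\ell(x+iy,E)\|\,dx\ge\ell(L(E_1)-t).
\]
Finitely many $E_1$ suffice. Thus $\log\|A_\ell\|\le\frac34\ell L_*$ on a set of measure at most $12t/L_*$. By (F4) and (F5), at most $C\ell+24tq/L_*$ of any $q$ consecutive orbit points satisfy $\log\|A_\ell\|\le\frac12\ell L_*$. For $\ell=\lfloor\beta q/(8C)\rfloor$ with $C\ge1$, this number is less than $\beta q/4$. So some transfer matrix of length $\ell$ inside $\Lambda$ has norm at least $e^{\ell L_*/2}$.

Assume $\psi\ne0$, and use ${\rm SU}(2)$ frames with first column $\Psi(n)/|\Psi(n)|$. The one-step matrices become upper triangular, with diagonal entries $(|\Psi(n+1)|/|\Psi(n)|)^{\pm1}$ and a bounded corner entry. Their product has norm at most $C\ell(\max_\Lambda|\Psi|/\min_\Lambda|\Psi|)^2$.
\end{proof}

We call a site of $\Lambda$ minimizing $|\Psi|$ a \emph{cut}. Cuts are useful because a solution satisfies
\begin{equation}\label{eq:trunc}
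 \|(H_z-E)(\psi\one_{[n,n')})\|\le|\Psi(n)|+|\Psi(n')|.
\end{equation}

\subsection{Almost critical energies}

For $0<\theta\le1$, let $\mathcal C(\ell,\theta)$ be the set of $E\in\R$ for which there are $x\in\T$ and a complex unit vector $\phi$, supported in an interval of $\ell$ sites, with
\[
 \|(H_x-E)\phi\|\le\theta,\qquad|\langle\phi,V'_x\phi\rangle|\le\theta.
\]

\begin{lemma}\label{lem:sard}
There is $C_1\ge1$ such that $|\mathcal C(\ell,\theta)|\le C\ell^{C_1}\theta^{1/6}$.
\end{lemma}

\begin{proof}
Put $t=\theta^{1/5}$. We may assume $t\le c/\ell$, since otherwise the bound is trivial. Approximate $V$ within $\theta$ in $C^1$ by a real trigonometric polynomial of degree $d\le C\log(1/\theta)$. Let $M(x)$ be the corresponding Dirichlet matrix on $[1,\ell]$, with eigenvalues $E_j(x)$, unit eigenvectors $\psi_j(x)$ and eigenprojections $\Pi_j(x)$.

With $P(x,E)=\det(E-M(x))$, one has $\Pi_j=\operatorname{adj}(E-M)/\partial_EP$ at $E=E_j$. Hence $E_j'$, $\|\Pi_j'\|_{\rm HS}^2$ and the entries of $\Pi_j$ are rational functions of $(e^{2\pi ix},E_j(x))$ of degree $(\ell d)^{O(1)}$. Apply B\'ezout's theorem on the irreducible component of $P=0$ containing the branch. Each of these functions is constant or takes every value at most $\Theta=(\ell d)^{O(1)}$ times. In particular $\int\|\Pi_j'\|_{\rm HS}\le2\ell^2\Theta$. The set
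\[
 B_j=\{x:|E_j'(x)|\le t\ \text{ or }\ \|\Pi_j'(x)\|_{\rm HS}\ge1/t\}
\]
has at most $C\Theta$ components, and $\int_{B_j}|E_j'|\le C\ell^2\Theta t$. So the $t$-neighborhood of $\bigcup_jE_j(B_j)$ has measure at most $(\ell d)^Ct\le C\ell^{C_1}\theta^{1/6}$.

Let $E$ lie outside this neighborhood. Fix $x$ and consider the indices with $|E_j(x)-E|\le t^3$. Their slopes have a common sign. Otherwise two branches would cross within distance $t^2$ of $x$, since their slopes exceed $t$ in modulus while they stay $t$-close to $E$. For two different such indices,
\[
 |\langle\psi_i,M'\psi_j\rangle|=|E_i-E_j|\,|\langle\psi_i,\psi_j'\rangle|\le2t^2.
\]
Hence $M'\ge t/2$ or $M'\le-t/2$ on the span of these $\psi_j$. A unit vector with $\|(M-E)\phi\|\le2\theta$ is within $2t^2$ of that span, so $|\langle\phi,M'\phi\rangle|\ge t/3>2\theta$. Therefore $E\notin\mathcal C(\ell,\theta)$.
\end{proof}

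\subsection{Hyperbolicity at small heights}

For the next lemma, let $q<q'$ be large consecutive denominators and put $\kappa=e^{-c_1q/2}$.

\begin{lemma}\label{lem:current}
Suppose that $E\in I$, that $y>0$ is small, and that $(E,y)$ is not hyperbolic.
\begin{enumerate}
\item If $y\ge\kappa$, then $E\in\mathcal C(2q,Cy)$.
\item If $y<\kappa$ and $E\notin\mathcal C(2q,\theta)$ with $\kappa^{1/2}\le\theta\le1$, then $y\le C\theta^{-1}e^{-c\theta q'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi\ne0$ be a bounded solution at $z=x+iy$. Choose a cut $n_j$ in each block $[jq,(j+1)q)$, and put $\phi_j=\psi\one_{[n_j,n_{j+1})}$ and $m_j=\|\phi_j\|$. Normalize $\sup m_j=1$ and fix $j_0$ with $m_{j_0}\ge1/2$. By \eqref{eq:trunc},
\[
 \|(H_z-E)\phi_j\|\le C\kappa^2M_j,\qquad M_j:=\max\{m_{j-1},m_j,m_{j+1}\}.
\]
Since $\im V(x+iy)=yV'(x)+O(y^3)$, the imaginary part of $\langle\phi_{j_0},(H_z-E)\phi_{j_0}\rangle$ gives $|\langle\phi_{j_0},V'_x\phi_{j_0}\rangle|\le C(\kappa^2/y+y^2)$. This proves (i). We turn to (ii).

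\step{i}{Separation of opposite velocities}
Call $j$ \emph{large} if $m_j\ge\kappa M_j$. Then $\|(H_x-E)\phi_j\|\le C\kappa m_j\le\theta m_j/4$, and so $|\langle\phi_j,V_x'\phi_j\rangle|>\theta m_j^2$. Call $j$ positive or negative according to the sign of this expression. The index $j_0$ is large; say it is positive.

Let $i$ be positive and $j$ negative. We claim that $|j-i|>D:=\lfloor c\theta q'\rfloor$. Translating $\phi_j$ by $(j-i)q$ sites changes the phase by at most $|j-i|/q'$. If the claim failed, we would obtain unit vectors $\phi,\phi'$, both supported in $[iq,(i+2)q)$, with residuals at most $\theta/2$ for $H_x-E$ and with opposite signs of $\langle\cdot,V_x'\cdot\rangle$. Multiply $\phi'$ by a phase so that $\operatorname{Re}\langle\phi,\phi'\rangle=0$. For some $t$, the unit vector $\phi\cos t+\phi'\sin t$ would then witness $E\in\mathcal C(2q,\theta)$.

\step{ii}{The current identity}
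Multiplying the equation by $\overline\psi$ and summing gives
\[
 \Bigl|\sum_{n=a}^b\im V(z+n\alpha)\,|\psi(n)|^2\Bigr|\le|\psi(a-1)\psi(a)|+|\psi(b)\psi(b+1)|.
\]
Apply this to the pieces $j_1,\dots,j_2$, where $[j_1,j_2]$ contains $j_0$ and no negative index. Put $S=\sum_{j_1}^{j_2}m_j^2\ge1/4$. A positive piece contributes at least $y\theta m_j^2/2$. Any other piece contributes at least $-Cym_j^2$ and has $m_j^2\le\kappa^2(m_{j-1}^2+m_{j+1}^2)$. Since $\kappa^2\ll\theta$,
\begin{equation}\label{eq:current}
 \tfrac14y\theta S\le m_{j_1-1}m_{j_1}+m_{j_2}m_{j_2+1}.
\end{equation}

\step{iii}{Choice of endpoints}
We may assume $D\ge4$. If there is no negative index to the right of $j_0$, then \eqref{eq:current} shows that $\sum_{j\ge j_0}m_j^2<\infty$, and we let $j_2\to\infty$. Otherwise the first negative index is preceded by $D$ indices that are not large. Iterating $m_j\le\kappa\max\{m_{j-1},m_{j+1}\}$ gives $m_{j_2}m_{j_2+1}\le\kappa^{D-2}$ in the middle of this stretch. The left side is treated in the same way. Hence $y\theta\le C\kappa^{D-2}\le Ce^{-D}$.
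\end{proof}

\begin{proposition}\label{prop:shift}
For every small $\gamma>0$ and all large $q$, there is a set $Z$ with $|Z|\le e^{-\gamma q/7}$ such that $(E,y)$ is hyperbolic for all $E\in I\setminus Z$ and $0<y\le e^{-\gamma q}$. For these $E$ and $y$, one has $\omega(E)=\omega(E,y)$.
\end{proposition}

\begin{proof}
Let $q=q_n<q_{n+1}<\cdots$ be the denominators, and let $\gamma\le c_1/(48C_1)$. Put
\begin{gather*}
 y_m=e^{-\gamma q_m},\qquad Y_m=y_mq_{m+1}^{-6C_1},\qquad\kappa_m=e^{-c_1q_m/2},\\
 Z=\bigcup_{m\ge n}\bigl(\mathcal C(2q_m,Cy_m)\cup\mathcal C(2q_{m+1},CY_m)\bigr).
\end{gather*}
Lemma~\ref{lem:sard} gives $|Z|\le C\sum_{m\ge n}q_m^{C_1}y_m^{1/6}\le y_n^{1/7}$.

Suppose that $E\in I\setminus Z$ and that $(E,y)$ is not hyperbolic, where $y_{m+1}<y\le y_m$. Lemma~\ref{lem:current}(i) at scale $q_m$ gives $y<\kappa_m$. At scale $q_{m+1}$ it gives $y>Y_m$. Hence $q_{m+1}^{6C_1}>e^{c_1q_m/4}$, and so $y_m\ge q_{m+1}^{-1/2}$. Lemma~\ref{lem:current}(ii) with $\theta=y_m$ now yields
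\[
 y\le Cq_{m+1}^{1/2}\exp(-cq_{m+1}^{1/2})<Y_m,
\]
a contradiction. The last assertion follows from (F2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}(ii)]
Let $(\alpha_k,V_k)\to(\alpha,V)$. A large denominator $q$ of $\alpha$ is eventually a denominator of $\alpha_k$. Put $y=e^{-\gamma q}$. For $E\in I\setminus Z$, (F2) gives $\omega_k(E,y)=\omega(E,y)=\omega(E)$ for large $k$. Also $\omega_k(E)=\omega_k(E,y)$ outside a set of measure $y^{1/7}$. Thus $\limsup_k|\{\omega_k\ne\omega\}\cap I|\le2y^{1/7}$. Let $q\to\infty$ and use the boundedness of the accelerations.
\end{proof}

\section{Reduction of the main theorems}\label{sec:red}

We state the two propositions proved in Sections~\ref{sec:branches}--\ref{sec:trans}, and deduce the remaining theorems from them. The frequency is now fixed.

To each $V$ and each $E_0$ with $L(E_0)>0$, Section~\ref{sec:branches} attaches a finite list of \emph{orders} $p_a\ge1$ and signs $\varsigma_a\in\{+,-\}$. Put
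\begin{equation}\label{eq:opm}
 \omega^\pm=\tfrac12\#\{a:p_a\text{ odd}\}+\#\{a:p_a\text{ even},\ \varsigma_a=\pm\}.
\end{equation}
Call $E_0$ \emph{double} if at least two orders are even. Call it \emph{simple} if it is not double and all orders are at most $2$.

\begin{proposition}\label{prop:local}
The following hold whenever $L(E_0)>0$.
\begin{enumerate}
\item If $E_0\in\Sigma$, the list is nonempty.
\item There are arbitrarily small $r>0$ such that, for both signs,
\[
 |\{E:0<\pm(E-E_0)<r,\ \omega(E)=\omega^\pm\}|\ge4r/5.
\]
\item If $E_0$ is simple, then $\omega(E_0)=\max\{\omega^+,\omega^-\}$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:generic}
Each of the following sets is contained in a shy set:
\begin{enumerate}
\item the potentials having an energy $E_0$ with $L(E_0)>0$ that is not simple;
\item for fixed $V_0\in X$, the directions $\delta$ such that, for some $\eps\ne0$, the potential $V_0+\eps\delta$ has two double energies at distance greater than $4$.
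\end{enumerate}
\end{proposition}

A missing value of the acceleration produces a double energy.

\begin{lemma}\label{lem:jump}
Let $L>0$ on an open interval $I$. If $\{\omega=s\}$ is null in $I$ while $\{\omega>s\}$ and $\{\omega<s\}$ are not, then $I$ contains a double energy.
\end{lemma}

\begin{proof}
Let $E_1,E_2\in I$ be density points of $\{\omega>s\}$ and $\{\omega<s\}$, respectively. By symmetry assume $E_1<E_2$. The function $E\mapsto\int_{E_1}^E(\one_{\{\omega>s\}}-\frac12)$ attains its maximum over $[E_1,E_2]$ at an interior point $E_0$. For all small $r$, the set $\{\omega>s\}$ fills at least half of $(E_0-r,E_0)$, and $\{\omega<s\}$ fills at least half of $(E_0,E_0+r)$. Proposition~\ref{prop:local}(ii) gives $\omega^->s>\omega^+$, both being integers. By \eqref{eq:opm}, at least two orders are even.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}(i)]
Let $E_0\in\Sigma$ be interior to $I$. The length of its list is $\omega^++\omega^-$, so $\omega^+$ or $\omega^-$ is positive. Apply Proposition~\ref{prop:local}(ii) and (F1).
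\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Suppose that all energies with $L>0$ are simple. By Proposition~\ref{prop:local}(ii)--(iii), each value of $\omega$ on $I$ is taken with positive measure. By Lemma~\ref{lem:jump}, so is each integer between two values. By Proposition~\ref{prop:generic}(i), the conclusion therefore fails only inside a shy set.

It fails exactly when there are an integer $s$ and rational compact intervals $I'\subset\operatorname{int}I$, with $L>0$ on $I$, for which one of two things happens. Either $\max_{I'}\omega\ge s$ and $\{\omega\ge s\}$ is null in $I$, or $\operatorname{int}I$ satisfies the hypothesis of Lemma~\ref{lem:jump}. By (F1) and Theorem~\ref{thm:all}(ii), each condition defines the intersection of an open and a closed set. The exceptional set is thus $F_\sigma$. Shy sets have empty interior \cite{HuSY}, so its complement is dense.
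\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $V_0$ one has $L(E,y)=\max\{L(E),\log\lambda+2\pi N|y|\}$, by the corresponding almost Mathieu formula \cite{Avila}. So $L>0$ and $\omega\in\{0,N\}$ on $\R$. The spectrum is symmetric about $0$, and $\|H_0e_0\|^2=2+4\lambda^2>4$. Hence it meets both $I_+=(2,2\lambda+4)$ and $I_-=-I_+$.

By Theorem~\ref{thm:all} and (F1), there is $\eps_0\in(0,1)$ such that, for $\|V-V_0\|_\rho<\eps_0$, one has $L>0$ on $[-2\lambda-4,2\lambda+4]$ and $\{\omega=N\}$ has positive measure in both $I_\pm$. The same is true of $\{\omega=0\}$, since $\Sigma\subset[-2\lambda-3,2\lambda+3]$. In this ball \eqref{eq:main} is an open condition, by Theorem~\ref{thm:all}(ii).

If \eqref{eq:main} fails, Lemma~\ref{lem:jump} gives a double energy in each of $I_\pm$, and their distance exceeds $4$. Proposition~\ref{prop:generic} now gives both prevalence statements. The exceptional directions form an $F_\sigma$ set, because $\eps$ ranges over a countable union of compact sets. Density follows as before.
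\end{proof}

\section{Eigenvalue branches at a fixed energy}\label{sec:branches}

We show that the approximate eigenvectors at a fixed energy come from finitely many phases. Each of these phases carries an isolated eigenvalue branch, whose order of vanishing is the integer $p_a$.

Fix a free ultrafilter on the set of denominators $q$. From now on, points, vectors and sites may depend on $q$. Limits are taken along the ultrafilter, and inequalities are asserted for a set of $q$ belonging to it. Constants and exponents such as $\beta,\gamma,\eta,\tau$ do not depend on $q$. A quantity is \emph{negligible} if its size is at most $e^{-cq}$ for some $c>0$. Otherwise its size is at least $e^{-o(q)}$, and we call it \emph{visible}. A bound valid for every $q$-dependent choice of a parameter is uniform, as one sees by taking a nearly worst choice.

Fix $V$ and $E_0$ with $L:=L(E_0)>0$, and write $A_\ell(x)=A_\ell(x,E_0)$. By (F3),
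\begin{equation}\label{eq:upper}
 \log\|A_m(x)\|\le Lm+o(q),\qquad m\le3q.
\end{equation}

\subsection{Large deviations}

The proof of the next lemma adapts the Fourier argument of \cite{Bourgain,BJ}.

\begin{lemma}\label{lem:ldt}
There is $C_0$ such that, for $\tau>0$ and $\ell\le q$,
\[
 |\{x:\log\|A_\ell(x)\|\le L\ell-\tau q\}|\le e^{-\tau q/C_0}.
\]
\end{lemma}

\begin{proof}
Put $u=\log\|A_{3q}\|$ and $U(x)=\sum_{|j|<q}q^{-2}(q-|j|)\,u(x+(j-q)\alpha)$. On the set in question, \eqref{eq:upper} gives $U\le3qL-\tau q+o(q)$, whereas $\int U\ge3qL$. Subharmonicity gives $|\hat u(k)|\le Cq/|k|$ \cite[Chapter~4]{Bourgain}. Hence
\[
 |\hat U(k)|\le\frac{Cq}{|k|}F_q(k\alpha),\qquad
 F_q(\theta):=\Bigl(\frac{\sin\pi q\theta}{q\sin\pi\theta}\Bigr)^2\le\min\{1,(2q\|\theta\|_\T)^{-2}\}.
\]
For $0<|k|<q$ we have $|\sin\pi qk\alpha|\le\pi|k|/q$, so $|\hat U(k)|\le C(q\|k\alpha\|_\T)^{-2}$. By (F4), these terms sum to at most $C$, and so do the values $F_q(k\alpha)$ over any $q$ consecutive $k$. Therefore $\sum_{0<|k|\le K}|\hat U(k)|\le C\log K$. The remaining modes have $L^2$ norm at most $CqK^{-1/2}$. Take $K=e^{\tau q/(4C)}$ and apply Chebyshev's inequality.
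\end{proof}

An approximate eigenvector causes a large deviation. If $\ell\le q$, and $\psi$ is a unit vector supported in $[1,\ell-2]$ with $\|(H_x-E_0)\psi\|\le r$, then
\begin{equation}\label{eq:drop}
 \|A_\ell(x)\|\le re^{L\ell+o(q)}.
\end{equation}
Indeed, up to sign each entry of $A_\ell$ equals $\det(H_x^\Lambda-E_0)$ for an interval $\Lambda\supset[1,\ell-2]$. Cramer's rule and \eqref{eq:upper} give $r^{-1}\le\|(H_x^\Lambda-E_0)^{-1}\|\le e^{L\ell+o(q)}/|\det(H_x^\Lambda-E_0)|$.

\subsection{Resonant phases}

\begin{definition}
A \emph{quasimode} at $x$ is a real unit vector $\psi$ for which $\|(H_x-E_0)\psi\|$ is negligible. The phase $x$ is \emph{resonant} if, for every $\beta>0$, it has a quasimode supported in $[-\beta q,\beta q]$. We write $x\sim x'$ if $\|x-x'-k\alpha\|_\T$ is negligible for some $k=o(q)$.
\end{definition}

\begin{lemma}\label{lem:finite}
\begin{enumerate}
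\item If $\psi$ is a quasimode at $x$ and $\psi(n)$ is visible, then $x+n\alpha$ is resonant.
\item The resonant phases fall into finitely many classes under $\sim$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On an interval of length $\beta q$, the vector $\psi$ differs from an exact solution by at most $e^{C\beta q}\|(H_x-E_0)\psi\|$. This is negligible for small $\beta$. By Lemma~\ref{lem:cut}, $|\Psi|$ is negligible at some site on each side of $n$, within distance $\beta q$. Truncate there and normalize.

(ii) Let $x_1,\dots,x_\nu$ be inequivalent resonant phases. By (F4), for each pair $a\ne a'$ at most one $|k|<q/2$ makes $\|x_a-x_{a'}-k\alpha\|_\T$ negligible, and this $k$ is not $o(q)$. So there is $\beta\in(0,1/10)$ such that
\begin{equation}\label{eq:sep}
 \|x_a-x_{a'}-k\alpha\|_\T\text{ is visible for }|k|\le\beta q,\text{ unless $a=a'$ and $k=0$.}
\end{equation}
Put $\ell=\lfloor\beta q\rfloor$. The points $x_a-j\alpha$, with $\ell/4\le j\le3\ell/4$, are at visible distances from one another. By \eqref{eq:drop}, they all satisfy $\log\|A_\ell\|\le L\ell-\tau q$ for some small $\tau>0$. By (F5) and Lemma~\ref{lem:ldt}, this set is covered by $C\ell$ arcs of negligible length. Hence $\nu\le3C$, where $C$ does not depend on $\beta$.
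\end{proof}

Choose representatives $x_a$ of all classes, and choose $\beta_0\in(0,1/100)$ so that \eqref{eq:sep} holds with $\beta=10\beta_0$. Let $\psi$ be a quasimode at $x_a$ supported in $[-2\beta_0q,2\beta_0q]$. By Lemma~\ref{lem:finite}(i) and \eqref{eq:sep},
\begin{equation}\label{eq:conc}
 \psi(n)\text{ is negligible unless }n=o(q).
\end{equation}
Two such quasimodes $\psi,\psi'$ cannot be orthogonal. Their Wronskian vanishes outside the supports, so it is negligible everywhere. At a site where $|\psi|$ is maximal, $\Psi'-t\Psi$ is therefore negligible for some $|t|\le q$. It remains negligible within distance $\beta q$ for small $\beta$, and elsewhere by \eqref{eq:conc}.

\subsection{The branches}

\begin{lemma}\label{lem:branch}
For each $a$ there is an interval $\Lambda_a$, with endpoints $\pm\beta_0q+O(1)$, such that the following hold.
\begin{enumerate}
\item Exactly one eigenvalue of $H^{\Lambda_a}_{x_a}$ is negligibly close to $E_0$. It extends to a bounded holomorphic function $E_a(z)$ on a disk of visible radius about $x_a$. So does its eigenvector $\psi_a(z)$, a real unit vector for real $z$.
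\item There is $c>0$ such that, for $0<\beta\le\beta_0/2$ and real $x$ negligibly close to $x_a$,
\begin{equation}\label{eq:tail}
 \|\psi_a(x)\one_{\{|n|\ge\beta q\}}\|\le e^{-c\beta q}.
\end{equation}
\item There are an integer $p_a\ge1$, a visible real $b_a$ with $|b_a|\le e^{o(q)}$, and $c_0>0$ such that, for negligible complex $\zeta$,
\begin{equation}\label{eq:taylor}
 E_a(x_a+\zeta)=E_0+b_a\zeta^{p_a}(1+o(1))+O(e^{-c_0q}).
\end{equation}
This expansion may be differentiated up to $p_a$ times.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Call a site $n$ \emph{bad} if, for some real $E$ negligibly close to $E_0$, there is a solution $\phi$ at phase $x_a$ with $\phi(n-1)=0$, $|\phi|\le1$ on $[n,0]$, and $\phi(n)$ visible. The sites $n=-\lfloor\beta_0q\rfloor$ and $n+1$ are not both bad. Otherwise the Wronskian of the two solutions would be visible at the left end, would vary by a negligible amount on $[n,0]$, and would be negligible at a cut. Take a left endpoint that is not bad, and choose the right endpoint in the same way.

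Every unit eigenvector with eigenvalue negligibly close to $E_0$ is now negligible at both endpoints, so it is a quasimode. There is at most one such eigenvalue, by the remark after \eqref{eq:conc}. There is at least one, since $x_a$ is resonant. The other eigenvalues lie at a visible distance, and analytic perturbation theory applies.

(ii) Take cuts of $\psi=\psi_a(x)$ in $\pm[\beta q/2,\beta q]$, and let $\phi$ be the part of $\psi$ outside them. Then $\|(H_x^{\Lambda_a}-E_a(x))\phi\|\le Ce^{-c_1\beta q/2}$. By the visible gap, the component of $\phi$ orthogonal to $\psi$ has norm at most $e^{-c_1\beta q/2+o(q)}$. The square of this norm is $\|\phi\|^2(1-\|\phi\|^2)$, and $\|\phi\|\to0$ by \eqref{eq:conc}.

(iii) Fix an integer $P>2C_0$. Suppose that the Taylor coefficients of $E_a-E_0$ at $x_a$ are negligible through order $P$. For small $\eta$, Cauchy's estimates and \eqref{eq:tail} give $\|(H_x-E_0)\psi_a(x)\|\le e^{-P\eta q}$ on the arc $|x-x_a|\le e^{-\eta q}$. By \eqref{eq:drop}, $\log\|A_q\|\le Lq-P\eta q/2$ on a translate of this arc. This contradicts Lemma~\ref{lem:ldt}. Let $b_a$ be the first visible coefficient and $p_a$ its order. Cauchy's estimates bound the higher terms.
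\end{proof}

The list used in Section~\ref{sec:red} consists of the orders $p_a$ and the signs $\varsigma_a=\operatorname{sgn}b_a$. The branches account for all small denominators in a window of length proportional to $q$. For the next lemma, let $y$ and $E-E_0$ be negligible, put $z=x+iy$, and let $\phi$ be supported in $[-\beta_0q/4,\beta_0q/4]$. Put $h=(H_z-E)\phi$.

\begin{lemma}\label{lem:invert}
At most one pair $(a,n)$ with $|n|\le\beta_0q/2$ makes $\|x+n\alpha-x_a\|_\T$ negligible. If there is none, then $\|\phi\|\le e^{o(q)}\|h\|$. If there is one and $E_a(z+n\alpha)\ne E$, put $\psi=\psi_a(z+n\alpha;\cdot-n)$. Then
\[
 \Bigl\|\phi-\frac{\psi\,\psi^{\mathsf T}h}{E_a(z+n\alpha)-E}\Bigr\|\le e^{o(q)}\|h\|.
\]
\end{lemma}

\begin{proof}
Uniqueness follows from \eqref{eq:sep}. If there is no pair, Lemma~\ref{lem:finite}(i) shows that no quasimode at $x$ is supported in $[-\beta_0q/4,\beta_0q/4]$. The resulting visible lower bound for $H_x-E_0$ survives a negligible perturbation. If there is a pair, then $\phi$ and $h$ are supported in $\Lambda_a+n$. Separate the isolated pole from the resolvent on this interval.
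\end{proof}

\section{Real zeros and acceleration}\label{sec:count}

We evaluate \eqref{eq:deriv} at an exponentially small height. Each real zero of $E_a-E$ contributes $\pi$, and Proposition~\ref{prop:shift} converts the result into the acceleration.

\begin{proof}[Proof of Proposition~\ref{prop:local}]
If $E_0\in\Sigma$, take a real bounded solution and translate it so that it is nearly maximal at $0$. Truncation at cuts shows that its phase is resonant. This proves (i).

Put $r=e^{-\gamma q}$ and $y=r^{20}$. Choose $\gamma$ so small that Proposition~\ref{prop:shift} applies at height $y$, and that three quantities are at most $y^{10}$: the error in \eqref{eq:taylor}, the bound \eqref{eq:tail} for $\beta=\beta_0/2$, and the factor in Lemma~\ref{lem:cut} for $\beta=\beta_0/10$. Consider energies with
\begin{equation}\label{eq:goodE}
 r/10\le\pm(E-E_0)\le r,\qquad E\notin Z\cup\mathcal C(q,Cy).
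\end{equation}
The excluded set has measure $o(r)$. To prove (ii), we show that $\omega(E)=\omega(E,y)=\omega^\pm$ for these $E$.

\step{i}{Zeros of the branches}
Put $f_a=E_a-E$ and $d_a=f_a+iyf_a'$. Let $J_a$ be the arc of radius $r^{1/(2p)}$ about $x_a$, where $p=\max p_a$. Use \eqref{eq:taylor} at real points $x_a+\xi$ with $\xi$ negligible. Outside $J_a$ one has $|f_a|\ge r$. Where $|f_a|\le r/20$, one has $|b_a\xi^{p_a}|\asymp r$, so $|f_a'|\ge r$ and $f_a'$ has the sign of $b_a\xi^{p_a-1}$. In particular $|d_a|\ge yr$ throughout. The number $n_a$ of zeros in $J_a$ is $1$ for odd $p_a$. For even $p_a$ it is $2$ or $0$, according to whether $b_a(E-E_0)>0$. Thus $\sum n_a=2\omega^\pm$.

The set $\{|f_a|\le r^3\}$ consists of $n_a$ intervals of length at most $2r^2$. On each of them $f_a'$ is constant up to a factor $1+o(1)$, since $|f_a''|\le e^{o(q)}$. Integrating the Poisson kernel on these intervals, and using $|f_a|\ge r^3$ elsewhere, gives
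\begin{equation}\label{eq:poisson}
 \int_{J_a}\frac{y(f_a')^2}{|d_a|^2}\,dx=\pi n_a+o(1),\qquad
 \int_{J_a}\frac{dx}{|d_a|^2}\le\frac C{yr^2}.
\end{equation}

\step{ii}{The Green function}
Let $z=x+iy$ and $g=(H_z-E)^{-1}e_0$. Since $E\notin\mathcal C(q,Cy)$, every $\phi$ supported in an interval of $q$ sites satisfies $\|\phi\|\le y^{-2}\|(H_z-E)\phi\|$. This follows by taking imaginary parts, as in Lemma~\ref{lem:current}(i).

Divide $\Z\setminus\{0\}$ into blocks of $\lfloor\beta_0q/10\rfloor$ sites. Split $g$ at their cuts into pieces $\phi_j$, with $\phi_0$ containing the origin. Then
\[
 (H_z-E)\phi_j=\one_{\{j=0\}}e_0+h_j,\qquad\sum_j\|h_j\|^2\le Cy^{20}\|g\|^2.
\]
Hence $\|g\|\le2y^{-2}$, $\|g-\phi_0\|\le Cy^6$ and $\|h_0\|\le Cy^8$. Define
\[
 g^0=\sum_a\sum_{-n\in\Lambda_a}\one_{J_a}(x+n\alpha)\,
 \frac{\psi_a(x+n\alpha;-n)}{d_a(x+n\alpha)}\,\psi_a(x+n\alpha;\cdot-n).
\]
By \eqref{eq:sep}, at most one term is nonzero. We claim that
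\begin{equation}\label{eq:green}
 \|g-g^0\|\le Cr^{-3}\qquad\text{for all }x.
\end{equation}
Apply Lemma~\ref{lem:invert} to $\phi_0$. In the polar term, replace $\psi_a$ by its value at the real point, with error $ye^{o(q)}$. Replace the denominator by $d_a$, with error $y^2e^{o(q)}$. Since $|d_a|\ge yr$, the total change is at most $r^{-2}e^{o(q)}$. If $x+n\alpha\notin J_a$, the polar term is at most $2/r$. Terms of $g^0$ with $|n|>\beta_0q/2$ are at most $y^{10}/(yr)$, by \eqref{eq:tail}. This proves \eqref{eq:green}.

\step{iii}{Evaluation of the integral}
The imaginary part of $\langle g,(H_z-E)g\rangle=\overline{g(0)}$ gives $-\im g(0)=\sum_n\im V(z+n\alpha)|g(n)|^2$. So \eqref{eq:deriv} becomes
\[
 2\pi\omega(E,y)=y\int_\T V'(x)\langle g,V_x'g\rangle\,dx+O\Bigl(\int_\T(y\|g\|+y^3\|g\|^2)\,dx\Bigr).
\]
By \eqref{eq:poisson}, $\int\|g^0\|^2dx=\sum_a\int_{J_a}|d_a|^{-2}\le Cy^{-1}r^{-2}$. In view of \eqref{eq:green}, the error term tends to zero, and replacing $g$ by $g^0$ in the main term costs $O(y^{1/2}r^{-4})=o(1)$. The Feynman--Hellmann formula reads
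\[
 f_a'(x)=\sum_m\psi_a(x;m)^2\,V'(x+m\alpha).
\]
Use it once for the inner product, and once for the sum over $n$ after the substitution $x\mapsto x-n\alpha$. We obtain
\[
 2\pi\omega(E,y)=\sum_a\int_{J_a}\frac{y(f_a')^2}{|d_a|^2}\,dx+o(1)=2\pi\omega^\pm+o(1).
\]
Both $2\omega(E,y)$ and $2\omega^\pm$ are integers, so they are equal. This proves (ii).

\step{iv}{Simple energies}
Upper semicontinuity and (ii) give $\omega(E_0)\ge\max\{\omega^+,\omega^-\}$. Suppose that $E_0$ is simple. Choose $E$ as in \eqref{eq:goodE}, on a side where $n_a=p_a$ for all $a$. Put $y_1=r^{1/4}$, and consider the path of pairs $(E',y')$ formed by the segments from $(E,y)$ to $(E,y_1)$ and from $(E,y_1)$ to $(E_0,y_1)$.

By \eqref{eq:taylor}, Rouch\'e's theorem and the maximum principle, for negligible $\zeta$,
\[
 E_a(x_a+\zeta)-E'=b_a(1+o(1))\prod_{i=1}^{p_a}(\zeta-\zeta_i),\qquad|\zeta_i|\le r^{1/2}e^{o(q)}.
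\]
The $\zeta_i$ are real when $E'=E$. Along the path, the left side therefore has modulus at least $r^{41}$ when $\im\zeta=y'$. Lemma~\ref{lem:invert} gives $\|\phi\|\le r^{-42}\|(H_{x+iy'}-E')\phi\|$ for all $x$ and all $\phi$ supported in $[-\beta_0q/4,\beta_0q/4]$. A bounded solution, truncated at cuts around a nearly maximal site, would violate this. So the path is hyperbolic, and
\[
 \omega(E_0)\le\omega(E_0,y_1)=\omega(E,y)\le\max\{\omega^+,\omega^-\}.\qedhere
\]
\end{proof}

\section{Transversality and parameter exclusion}\label{sec:trans}

We show that the first variations of different branches are independent, with only a subexponential loss. A Borel--Cantelli argument then excludes exponentially close critical values.

Enumerate the functions $1,\cos2\pi x,\sin2\pi x,\cos4\pi x,\dots$, and scale them to obtain $W_j\in X$ with $\|W_j\|_\rho=2^{-j}$, $j\ge1$. For a distribution $\sigma$ on $\T$, put $\hat\sigma(n)=\sigma(e^{2\pi in\,\cdot})$ and $\|\sigma\|_*=\sup_j|\sigma(W_j)|$.

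\subsection{Independence of the first variations}

The first variation of $E_a(x)$ with respect to the potential is the probability measure
\[
 \mu_{a,x}(W)=\sum_n\psi_a(x;n)^2\,W(x+n\alpha).
\]
Put $\mu_a=\mu_{a,x_a}$ and $\mu_a^{(k)}=\partial_x^k\mu_{a,x}|_{x=x_a}$. The atoms may be only $1/(2q)$ apart, whereas $\|\cdot\|_*$ controls only a small multiple of $q$ Fourier modes. The next lemma, proved in Appendix~\ref{app}, closes this gap.

Fix $k\ge0$, and let $\sigma(f)=\sum_{v\in Y}\sum_{i\le k}c_{v,i}f^{(i)}(v)$, where $Y\subset\T$ is finite, the coefficients are real, and $\sum|c_{v,i}|\le e^{o(q)}$. Call $\sigma$ \emph{thin} if there is $c>0$ with the following property. For every small $\beta>0$, after at most $\beta q$ points are removed from $Y$, the remaining $|c_{v,i}|$ sum to at most $e^{-c\beta q}$.

\begin{lemma}\label{lem:extra}
If $\sigma$ is thin and $\|\sigma\|_*$ is negligible, then $\max_{|n|\le Kq}|\hat\sigma(n)|$ is negligible for every fixed $K$.
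\end{lemma}

By \eqref{eq:tail}, finite combinations of the measures $\mu_a$ with bounded coefficients are thin. So is $\mu_a^{(k)}$. Indeed, derivatives of $\psi_a$ of order at most $k$ agree with difference quotients of step $h$ up to $he^{o(q)}$, and we may take $h=e^{-c\beta q/(k+1)}$ with $c$ from \eqref{eq:tail}.

\begin{lemma}\label{lem:indep}
The norm $\|\sigma\|_*$ is visible in each of the following cases:
\begin{enumerate}
\item $\sigma=\mu_a^{(k)}$ with $k\ge1$;
\item $\sigma=\mu_a-\mu_{a'}$ with $a\ne a'$;
\item $\sigma=t(\mu_a-\mu_{a'})+\tilde t(\tilde\mu_e-\tilde\mu_{e'})$, where $\max\{|t|,|\tilde t|\}=1$, $a\ne a'$, and $e\ne e'$ are classes at a second energy $\tilde E_0$ with $|E_0-\tilde E_0|>4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\|\sigma\|_*$ is negligible. By Lemma~\ref{lem:extra}, $\sigma(f)$ is negligible for every trigonometric polynomial $f$ of degree $O(q)$ and size at most $e^{o(q)}$.

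Let $Y$ be $1/(4q)$-separated and $v_0\in Y$. In the matrix $(F_{6q}(v-v'))_{v,v'\in Y}$ the diagonal entries are $1$, and the other entries of a row sum to at most $2\sum_j(3j)^{-2}<1/2$. So a combination $f_Y$ of translates of $F_{6q}$, of size at most $Cq$, equals $1$ at $v_0$ and vanishes on the rest of $Y$.

(i) Take $Y=\{x_a+n\alpha:n\in\Lambda_a\}$ and $v_0=x_a+n_0\alpha$, where $\psi_a(x_a;n_0)$ is visible. For $f(v)=(e^{2\pi iv}-e^{2\pi iv_0})^kf_Y(v)^{k+1}$ one finds $|\sigma(f)|=k!(2\pi)^k\psi_a(x_a;n_0)^2$. This is visible, a contradiction.

(ii)--(iii) We first show that, for every $v_0$, the atoms of $\sigma$ negligibly close to $v_0$ have negligible total signed mass. Let $Y$ be the $1/(2q)$-separated set of atoms of one of the measures, and let $v_1$ be its point nearest to $v_0$. Form $f_{Y'}$ for $Y'=\{v_0\}\cup(Y\setminus\{v_1\})$. If $v_1-v_0$ is visible, multiply it by $(e^{2\pi iv}-e^{2\pi iv_1})/(e^{2\pi iv_0}-e^{2\pi iv_1})$. The product of these polynomials over the measures involved vanishes at all atoms visibly far from $v_0$. It is negligibly close to $1$ at the other atoms. The assertion follows.

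By \eqref{eq:conc}, atoms of $\mu_a$ with visible mass lie in the class of $x_a$, and such atoms exist. Since $x_a\not\sim x_{a'}$, this is a contradiction in case (ii).

In case (iii) assume $t=1$. A visible atom of $\mu_a$ must be cancelled by one of $\tilde\mu_e$ or $\tilde\mu_{e'}$, say the first. Then $x_a-\tilde x_e-k\alpha$ is negligible for some $k=o(q)$, and neither $x_{a'}$ nor $\tilde x_{e'}$ is equivalent to $x_a$. Consequently
\[
 \psi_a(x_a;n)^2+\tilde t\,\tilde\psi_e(\tilde x_e;n+k)^2
\]
is negligible for $n=o(q)$, and for all other $n$ by \eqref{eq:conc}. Summing over $n$ gives $\tilde t\to-1$. The two eigenvectors therefore have the same potential energy up to $o(1)$. Their kinetic energies lie in $[-2,2]$, so $|E_0-\tilde E_0|\le4$. This is a contradiction.
\end{proof}

\subsection{The exceptional sets}

Fix $\eta>0$, put $R=e^{-\eta q}$, and divide $\T$ into $\lceil1/R\rceil$ equal closed arcs. A \emph{test function} on $X$ is the zero function or one of the functions
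\[
 V\longmapsto\max_{x\in J}\partial_x^kE_j^\Lambda(x;V),\qquad
 V\longmapsto\min_{x\in J}\partial_x^kE_j^\Lambda(x;V).
\]
Here $J$ is one of the arcs, $0\le k\le q$, $\Lambda\subset[-q,q]$, and $E_j^\Lambda$ is the $j$-th eigenvalue of $H_x^\Lambda$. There are at most $Cq^4/R$ test functions, and they are continuous.

For $d=1,2$, let $\mathcal X_d(q,\eta)$ be the closed set of $V$ with the following property. There are distinct $j_1,\dots,j_d\le q$ and a map $\Phi:X\to\R^d$, each component of which is a difference of two test functions, such that
\begin{equation}\label{eq:exc}
 |\Phi(V)|\le R^{20},\qquad
 \Bigl|\Phi\Bigl(V+\sum_{i=1}^ds_iW_{j_i}\Bigr)-\Phi(V)\Bigr|\ge R|s|\quad\text{for }|s|\le R.
\end{equation}

\begin{lemma}\label{lem:exc}
Suppose that $V$ has an energy that is not simple, and put $d=1$; or that $V$ has two double energies at distance greater than $4$, and put $d=2$. Then, for every small $\eta$, the ball of radius $R^{21}$ about $V$ lies in $\mathcal X_d(q,\eta)$ for infinitely many $q$.
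\end{lemma}

\begin{proof}
Let $J$ be an arc of the partition containing $x_a$. If $p_a$ is even, \eqref{eq:taylor} shows that the maximum or the minimum of $E_a$ on $J$ equals $E_0+O(e^{-c_0q})$. If $p_a\ge3$, the maximum or the minimum of $\partial_x^{p_a-2}E_a$ on $J$ is $O(e^{-c_0q})$. These extrema are values of test functions $T$ at $V$, with $k=0$ and $k=p_a-2$, respectively.

The isolated eigenvalue is bounded and holomorphic jointly in the phase and the potential, on a ball of visible radius. By Cauchy's estimates, for $\|\tilde V-V\|_\rho\le R$ and $\|W\|_\rho\le R$,
\begin{equation}\label{eq:lin}
 T(\tilde V+W)-T(\tilde V)=\mu_a^{(k)}(W)+O(Re^{o(q)}\|W\|_\rho).
\end{equation}
This holds first for each $x\in J$, and hence for the extremum.

For a double energy, take as a component of $\Phi$ the difference of the test functions of two even classes. For $d=1$ and an energy with some $p_a\ge3$, take the single test function with $k=p_a-2$. If $21\eta<c_0$, then $|\Phi|\le R^{20}$ on the ball.

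Let $\sigma_1,\dots,\sigma_d$ be the linear parts of the components in \eqref{eq:lin}. By Lemma~\ref{lem:indep}, $\sigma_1(W_{j_1})$ is visible for some $j_1$. For $d=2$, apply Lemma~\ref{lem:indep}(iii) to a multiple of $\sigma_1(W_{j_1})\sigma_2-\sigma_2(W_{j_1})\sigma_1$. It gives $j_2$ for which $\det(\sigma_i(W_{j_l}))$ is visible. The indices are at most $q$, because $|\sigma_i(W_j)|\le2^{-j}e^{o(q)}$. The matrix has an inverse of norm at most $e^{o(q)}$, so \eqref{eq:lin} gives the second inequality in \eqref{eq:exc}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generic}]
Let $\mathbb P$ be the law of $W=\sum t_jW_j$, where the $t_j$ are independent and uniform on $[-1,1]$. It has compact support in $X$.

Fix $\Phi$ and $j_1,\dots,j_d$, and condition on all other $t_j$. Two solutions of \eqref{eq:exc} in the resulting $d$-plane that are at distance at most $R$ are at distance at most $2R^{19}$. So the solutions in a bounded cube have measure at most $CR^{18d}$. There are at most $q^CR^{-2d}$ choices of $\Phi$ and the indices. Hence, for every $V_1\in X$ and $1/m\le|\eps|\le m$,
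\begin{equation}\label{eq:prob}
 \mathbb P\{W:V_1+\eps W\in\mathcal X_d(q,\eta)\}\le C_m\,q^CR^{16d}.
\end{equation}
By the Borel--Cantelli lemma, every translate of $\bigcup_{\eta}\limsup_q\mathcal X_1(q,\eta)$ is $\mathbb P$-null, where $\eta$ runs over the positive rationals. With Lemma~\ref{lem:exc}, this proves (i).

For (ii), let $\mathcal D(q,\eta,m)$ be the set of $\delta$ such that $V_0+\eps'\delta\in\mathcal X_2(q,\eta)$ for some $\eps'\in R^{22}\Z$ with $1/m\le|\eps'|\le m$. If $\delta$ is as in (ii), round $\eps$ to this grid. The potential moves by less than $R^{21}$ for large $q$, so $\delta\in\limsup_q\mathcal D(q,\eta,m)$ for some $m$ and some rational $\eta$. By \eqref{eq:prob}, every translate of $\mathcal D(q,\eta,m)$ has probability at most $C_mq^CR^{32-22}$. This is summable in $q$, and (ii) follows.
\end{proof}

\appendix

\section{Proof of the extrapolation lemma}\label{app}

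\begin{proof}[Proof of Lemma~\ref{lem:extra}]
Since $|\hat\sigma(n)|\le Ce^{C|n|}\|\sigma\|_*$, the conclusion holds for some $K>0$. It suffices to pass from $K$ to $(1+\vartheta)K$, with $\vartheta>0$ depending only on $k$ and the thinness constant $c$. Put $\tau=\sqrt{6\vartheta}$, and fix $\vartheta$ so that
\[
 2\tau(k+1)<c/4,\qquad2\tau+3\vartheta<\log(4/3).
\]
Let $\beta$ be small, and put $D=Kq$, $m=(k+1)\lceil\beta q\rceil$ and $h=6m/D<1$. List the numbers $e^{2\pi iv}$ for the removed points $v$, each $k+1$ times, and complete the list to $\zeta_1,\dots,\zeta_m$ on the unit circle. Define
\[
 B(w)=\prod_{j=1}^m\frac{1-\zeta_jw}{1-(1-h)\zeta_jw},\qquad\text{so that}\qquad
 \frac1{B(w)}=\prod_{j=1}^m\Bigl(1+\frac{h\zeta_jw}{1-\zeta_jw}\Bigr).
\]
Estimating each factor gives
\[
 |B|\le e^{hm}\ \text{ on }|w|=1,\qquad
 |B|\le3^m\ \text{ on }|w|=1+\tfrac h2,\qquad
 |1/B|\le e^{\tau m}\ \text{ on }|w|=e^{-h/\tau}.
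\]
Let $T$ be the Taylor polynomial of $1/B$ of degree $\lfloor\vartheta D\rfloor$. Its coefficients are at most $e^{\tau m+h\vartheta D/\tau}=e^{2\tau m}$. Then $BT=1+\sum_{j>\vartheta D}a_jw^j$, and Cauchy's estimates on the first two circles give
\begin{equation}\label{eq:coef}
 |a_j|\le De^{(2\tau+h)m},\qquad|a_j|\le D\,4^me^{-jh/3}.
\end{equation}

For $D<n\le(1+\vartheta)D$, put $f(x)=e^{2\pi inx}(BT)(e^{-2\pi ix})$. Then
\[
 \hat\sigma(n)=\sigma(f)-\sum_{\vartheta D<j\le2D}a_j\hat\sigma(n-j)-\sum_{j>2D}a_j\hat\sigma(n-j).
\]
The function $f$ vanishes to order $k+1$ at the removed points. By thinness and \eqref{eq:coef}, $|\sigma(f)|\le q^Ce^{(2\tau+h)m-c\beta q}$. This is negligible once $\beta$ is so small that $h(k+1)<c/4$.

In the first sum $|n-j|\le D$, so the coefficients $\hat\sigma(n-j)$ are negligible, with an exponent independent of $\beta$. By \eqref{eq:coef}, that sum is negligible for small $\beta$.

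In the last sum $|\hat\sigma(n-j)|\le j^ke^{o(q)}$. Since $2Dh/3=4m$, that sum is at most $4^me^{-4m+o(q)}$, which is negligible. Negative $n$ follow by conjugation.
\end{proof}

\end{document}
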